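# A Kernel Compression Approach Toward Proper Learning of Spherical Gaussian Mixtures in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This work gives a quasi-polynomial algorithm for *properly* learning a mixture of $k$ identity-covariance Gaussians in $\mathbb R^d$. The algorithm returns a mixture of at most $k$ such Gaussians within total variation distance $\varepsilon$ of the target. It uses $\mathrm{poly}(d)\,(k/\varepsilon)^{O(\log k)}$ samples and operations, and assumes nothing about the separation, weights or norms of the means. Earlier proper learners take time exponential in $k$, whereas earlier fast learners return either far more than $k$ components or a distribution of another form. We first treat every point of a large candidate set as a possible mean and fit the weights by linear programming. We then show that this overfitted mixture can be *compressed* to $k$ components, because its Gaussian kernel features lie close, on average, to a $k$-dimensional subspace. The candidate set comes from a multiscale tensor rounding procedure, which also lowers the exponent $O(\log^2k)$ of the overfitted learner of Diakonikolas and Kane to $O(\log k)$. The result extends to an unknown common variance. To our knowledge, this is the first proper learner for these mixtures whose running time is subexponential in $k$.

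## 1 Introduction

### 1.1 Background

Fitting a Gaussian mixture to unlabeled points is one of the oldest problems in statistics [1]. A user who fits $k$ components normally expects $k$ means and $k$ weights in return. An estimator with this property is called *proper*. For spherical components, about $dk/\varepsilon^2$ samples suffice to reach total variation error $\varepsilon$, up to logarithmic factors [2]. The difficulty is computational.

The proper learner of Suresh, Orlitsky, Acharya and Jafarpour [3] reduces the dimension and then searches exhaustively, at cost $\mathrm{poly}(d)(k/\varepsilon)^{O(k^2)}$. Diakonikolas and Kane [4] reached quasi-polynomial time, but they point out that their hypothesis has many more than $k$ components. Do and Dao [5] recently obtained polynomial time with a hypothesis that is a sampler, and they list proper learning at polynomial cost as open. For proper learning, even a subexponential dependence on $k$ has not been available.

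### 1.2 Motivation and The Proposed Work

One cannot obtain a proper learner by recovering the parameters. Without separation, very different sets of means can produce nearly identical densities, and distinguishing them takes exponentially many samples [6]. We therefore look for *some* $k$ means that explain the data.

**Theorem 1 (Quasi-Polynomial Proper Learning).** *There is a randomized algorithm that receives $k\ge2$, $\varepsilon\in(0,1/2)$ and samples from an arbitrary mixture of at most $k$ Gaussians $N(x_i,I)$ in $\mathbb R^d$. It uses*
$$\mathrm{poly}(d)\cdot(k/\varepsilon)^{O(\log k)}$$
*samples and operations. With probability at least $9/10$, it returns a mixture of at most $k$ identity-covariance Gaussians within total variation distance $\varepsilon$ of the target.*

The proof has three ingredients.

- We compress a large mixture to $k$ components in polynomial time, provided it is close to some $k$-component mixture in two Gaussian kernel norms (Theorem 2).
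- We build a tree of candidate means in which each level halves the radius and each node has only $k^{O(1)}$ children (Proposition 2).
- We use the same tree as a decoder to estimate the required kernel values, even when the components form long overlapping chains (Proposition 3).

## 2 Preliminaries and Related Work

**Definition 1.** Let $\varphi$ be the standard Gaussian density. For a finitely supported signed measure $\tau$ and $\gamma>0$, put
$$p_\tau=\tau*\varphi,\qquad G_\tau^\gamma(z)=\int e^{-\gamma|x-z|^2}d\tau(x),\qquad \|\tau\|_\gamma^2=\int G^\gamma_\tau\,d\tau .$$
Thus $\|\cdot\|_\gamma$ is the maximum mean discrepancy norm of a Gaussian kernel [7]. We write $d_{\rm TV}(p,q)=\frac12\|p-q\|_1$.

**Problem Formulation.** *Given samples from $p_\mu$, where $\mu=\sum_{i\le k}w_i\delta_{x_i}$ is a probability measure, find a probability measure $\hat\mu$ with at most $k$ atoms such that $d_{\rm TV}(p_\mu,p_{\hat\mu})\le\varepsilon$.*

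We work in the real-number model, with elementary functions and Gaussian random variables at unit cost. A symmetric eigendecomposition is charged polynomial cost.

The following standard facts are used throughout.

- **(F1)** If $Z\sim N(0,I_n)$, then $\Pr(|Z|>\sqrt n+s)\le e^{-s^2/2}$, and $\mathbb E|Z|^q\le(n+q)^{q/2}$ for even $q$. Also $d_{\rm TV}(N(x,I),N(y,I))\le|x-y|/2$.
- **(F2)** The average of $N$ independent copies of a vector $X$ is within $\eta$ of $\mathbb EX$, except with probability $\mathbb E|X|^2/(N\eta^2)$. For matrices we use the Frobenius norm.
- **(F3)** A polynomial $f$ of degree at most $t$ in Gaussian variables satisfies $\mathbb Ef^4\le9^t(\mathbb Ef^2)^2$ [8].
- **(F4)** Let $g$ be analytic and bounded by $M$ inside the ellipse with foci $\pm1$ whose semi-axes sum to $\varrho>1$. Its Chebyshev interpolant of degree $J$ has error at most $4M\varrho^{-J}/(\varrho-1)$ on $[-1,1]$ [9, Theorem 8.2]. By Bernstein's inequality, a polynomial $f$ of degree $J$ satisfies $|f(y)|\le(2|y|+1)^J\max_{[-1,1]}|f|$ for all $y\in\mathbb C$.

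Existing learners fall into three groups, compared in Table 1.

**Table 1.** Learners with no restriction on the means or weights.

| Method | Hypothesis | Time, up to $\mathrm{poly}(d)$ |
|---|---|---|
| Suresh et al. [3] | $k$ components | $(k/\varepsilon)^{O(k^2)}$ |
| Diakonikolas and Kane [4] | $\ell\gg k$ components | $(k/\varepsilon)^{O(\log^2k)}$ |
| Do and Dao [5] | sampler | $\mathrm{poly}(k/\varepsilon)$ |
| Theorem 1 | $k$ components | $(k/\varepsilon)^{O(\log k)}$ |

### 2.1 Proper Learning

Besides [3], Doss, Wu, Yang and Zhou [10] and He and Cheng [11] give proper estimators for bounded means. The latter attains the optimal statistical rate in polynomial time for each fixed $k$. These methods end with a search whose cost is at least exponential in $k$.

### 2.2 Overfitted Learning

The closest work is [4]. It estimates a moment matrix of rank at most $k$, derives a small cover of the means, and fits weights on the cover by convex optimization. We follow this outline, but construct the cover differently and use a different fitting criterion. Our rounding step is related to the random reweighting used for tensor decomposition by Barak, Kelner and Steurer [12].

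Reducing the support of a measure while preserving its leading kernel features and controlling the residual is a technique from kernel quadrature, developed by Hayakawa, Oberhauser and Lyons [13]. What we add is that closeness to a $k$-atomic measure forces the residual to be small at rank $k$, and that this yields a total variation guarantee with $k$ atoms.

### 2.3 Improper Learning

Polynomial-time improper learners are known for means of norm $O(\sqrt{\log k})$ [14] and, more recently, for arbitrary means [5]. The latter work splits a sample into independent views, a device known as data fission [15]. It uses one view to select a nearby center and another for estimation. We use this device and its elementary bound for nearest-center errors, and apply them along a whole tree.

## 3 Methodology

### 3.1 Overview

Section 3.2 proves the compression theorem, which is deterministic. The remaining sections produce its input. Section 3.3 gives the sampling tools, and Section 3.4 reduces the dimension to $O(k^2)$. Section 3.5 constructs the candidate means, Section 3.6 estimates $G^\gamma_\mu$ at the candidates, and Section 3.7 fits the weights. Every estimate uses fresh samples. Two longer proofs appear in the Supplementary Material.

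Throughout, $A$ is a sufficiently large absolute constant, and
$$\delta=\Big(\frac{\varepsilon}{Ak}\Big)^4,\qquad L=\log(k/\delta).$$
We call a quantity *quasi-polynomial* if it is at most $e^{O(L\log k)}=(k/\varepsilon)^{O(\log k)}$.

### 3.2 Compression to $k$ Components

**Lemma 1.** *If $\tau$ has at most $m$ atoms, then $\|p_\tau\|_1\le\sqrt m\,\|\tau\|_{1/4}$.*

*Proof.* The functions $h_x=\sqrt{\varphi(\cdot-x)}$ satisfy $\langle h_x,h_y\rangle_{L^2}=e^{-|x-y|^2/8}$. Hence $T=\int h_x\otimes h_x\,d\tau(x)$ has rank at most $m$ and Hilbert–Schmidt norm $\|\tau\|_{1/4}$. Let $M_g$ be multiplication by a function with $|g|\le1$. Then
$$\int g\,p_\tau=\operatorname{tr}(M_gT)\le\|T\|_{\rm tr}\le\sqrt m\,\|T\|_{\rm HS}.$$
Take $g=\operatorname{sign}p_\tau$. ∎

**Theorem 2 (Compression).** *Let $\nu$ be a probability measure on a finite set $S\subset\mathbb R^n$. Suppose that a probability measure $\mu$ with at most $k$ atoms satisfies*
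$$\|\mu-\nu\|_{1/4}\le\Delta,\qquad\|\mu-\nu\|_{1/2}\le\Delta,\qquad\Delta\le1 .$$
*From $\nu$ and $k$ alone, one can compute in $\mathrm{poly}(|S|,n)$ operations a probability measure $\hat\mu$ on at most $k$ points of $S$ such that*
$$d_{\rm TV}(p_\mu,p_{\hat\mu})\le5k^{3/4}\sqrt\Delta .$$

*Proof.* Take unit vectors $\psi_x$ in a Hilbert space with $\langle\psi_x,\psi_y\rangle=e^{-|x-y|^2/4}$. Coordinates for those with $x\in S$ are obtained by factoring their Gram matrix. Put $T_\tau=\int\psi_x\otimes\psi_x\,d\tau$. Then
$$\Big|\int\psi_x\,d\tau\Big|=\|\tau\|_{1/4},\qquad\|T_\tau\|_{\rm HS}=\|\tau\|_{1/2}.$$

*The features are nearly $k$-dimensional.* Let $Q$ project onto the top $\min(k,|S|)$ eigenvectors of $T_\nu$, and let $e_x=|\psi_x-Q\psi_x|$. Let $Q_0$ project onto the span of the features of the atoms of $\mu$. We have $\operatorname{tr}T_\nu=1=\operatorname{tr}(Q_0T_\mu)$, and $Q$ maximizes $\operatorname{tr}(QT_\nu)$ among projectors of rank at most $k$. Therefore
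$$\sum_x\nu_xe_x^2=1-\operatorname{tr}(QT_\nu)\le\operatorname{tr}\big(Q_0(T_\mu-T_\nu)\big)\le\sqrt k\,\Delta .$$
In particular, $\sum_x\nu_xe_x\le k^{1/4}\sqrt\Delta$.

*Elimination.* Start with the weight vector $a=\nu$. While $a$ has more than $k$ positive entries, find $v\ne0$, supported on those entries, with $\sum_xv_xQ\psi_x=0$.

Choose the sign of $v$ so that $\sum_xv_xe_x\le0$ and some entry of $v$ is negative. If the sum is negative, a negative entry exists because $e_x\ge0$. If it is zero, we may use either sign.

Move $a$ in direction $v$ until an entry vanishes. After at most $|S|$ steps, $a\ge0$ has at most $k$ atoms, and
$$\sum_xa_xQ\psi_x=\sum_x\nu_xQ\psi_x,\qquad\sum_xa_xe_x\le\sum_x\nu_xe_x .$$

*Error.* These relations give $\|a-\nu\|_{1/4}\le2k^{1/4}\sqrt\Delta$, so $\|a-\mu\|_{1/4}\le3k^{1/4}\sqrt\Delta$. The measure $a-\mu$ has at most $2k$ atoms. By Lemma 1,
$$\|p_a-p_\mu\|_1\le E:=3\sqrt2\,k^{3/4}\sqrt\Delta .$$
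The mass of $a$ is therefore within $E$ of $1$. Normalizing $a$ gives $\hat\mu$ with $\|p_{\hat\mu}-p_\mu\|_1\le2E$. If $a=0$, then $E\ge1$ and any point mass on $S$ will do. ∎

### 3.3 Independent Views and Anchors

Let $Y\sim N(x,I_n)$, where $x$ is unknown, and suppose $\sum_js_j^{-1}\le1$. By Cauchy–Schwarz, $\operatorname{diag}(s_j)-\mathbf1\mathbf1^T$ is positive semidefinite. Add to copies of $Y$ centered Gaussian noise having this covariance in each coordinate. The results are independent with laws $N(x,s_jI)$.

We can thus turn one sample into the following views, which are independent given $x$:
$$V\sim N(x,4I),\qquad\tilde Y=x+2(Z+\mathrm iZ'),\qquad Y_l\sim N(x,2^{l+1}I)\quad(l=1,\dots,h).$$
Here $h$ is any integer, $Z,Z'$ are independent standard Gaussians, and $Z'$ is generated by the algorithm. Each coordinate of $Z+\mathrm iZ'$ has a rotation-invariant law in $\mathbb C$. Hence
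$$\mathbb Ef(\tilde Y)=f(x)\quad\text{for every polynomial }f. \tag{1}$$

For a center $c$ and a radius $R$, define the *window* $W_c=\mathbb 1\{|V-c|\le2R\}$, and let $\omega_c(x)=\mathbb E[W_c\mid x]$.

**Lemma 2.** *Let $R\ge8\sqrt n$. If $|x-c|\le R$, then $\omega_c(x)\ge1-e^{-R^2/16}\ge\frac12$. For every $x$ and every even $q\le R^2$,*
$$\mathbb E\Big[W_c\max\big(R,|x-c|,|\tilde Y-c|\big)^q\,\Big|\,x\Big]\le(11R)^q. \tag{2}$$

*Proof.* The first claim follows from (F1). When $W_c=1$, the maximum is at most $2R+|V-x|+2|Z|+2|Z'|$. By (F1), its $L^q$ norm is at most $2R+6\sqrt{n+q}\le11R$. ∎

**Lemma 3.** *Let $N=\lceil w^{-1}\log(100k)\rceil$ and $r=\sqrt n+\sqrt{2\log(100N)}$. From $N$ samples one can find at most $k$ points, called anchors, such that with probability at least $0.98$ every atom of weight at least $w$ is within $3r$ of an anchor.*

*Proof.* With this probability, every such atom generates a sample and all noise vectors have norm at most $r$. Greedily select samples at pairwise distances greater than $2r$, stopping if $k$ have been selected. On the stated event, the selected samples come from different atoms, and every sample is within $2r$ of a selected one. ∎

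**Lemma 4.** *Let $M=\sum_{i\le k}m_iv_iv_i^T$ with $m_i\ge0$. Let $\hat M$ be symmetric with $\|\hat M-M\|_{\rm op}\le\eta$, and let $Q$ project onto its top $k$ eigenvectors. Then $m_i|v_i-Qv_i|^2\le2\eta$ for every $i$.*

*Proof.* We may assume that the dimension exceeds $k$, since otherwise $Q=I$. By Weyl's inequality, the remaining eigenvalues of $\hat M$ are at most $\eta$. Thus $(I-Q)M(I-Q)\preceq2\eta I$. ∎

### 3.4 Reduction of the Dimension

The next step is the spectral projection of Vempala and Wang [16], applied around each anchor.

**Proposition 1.** *With $\mathrm{poly}(d,k,1/\delta)$ samples and operations, one can find an orthogonal projector $\Pi$ of rank at most $k(k+1)$ such that $d_{\rm TV}(p_\mu,p_{\Pi\mu})\le\delta$ with probability at least $0.97$. Here $\Pi\mu$ is the image of $\mu$.*

*Proof.* Apply Lemma 3 in $\mathbb R^d$ with $w=\delta/(2k)$, and use windows of radius $\max(3r,8\sqrt d)$. By (1), each anchor $c$ satisfies
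$$\mathbb E\,\mathrm{Re}\big[W_c(\tilde Y-c)(\tilde Y-c)^T\big]=\sum_iw_i\omega_c(x_i)(x_i-c)(x_i-c)^T .$$
By (2) and (F2), polynomially many samples estimate all these matrices within $w\delta^2/4$, with probability at least $0.99$.

Let $\Pi$ project onto the span of the anchors and the top $k$ eigenvectors of each estimate. By Lemmas 2 and 4, every atom of weight at least $w$ is within $\delta$ of this span. The other atoms have total weight at most $\delta/2$. Now apply (F1). ∎

Projecting the samples gives exact samples from a mixture with at most $k$ components in the range of $\Pi$. Total variation distances between mixtures with means in this range are the same there as in $\mathbb R^d$. **In Sections 3.5–3.7 we therefore assume that the dimension is $n\le2k^2$.**

### 3.5 Construction of the Candidate Tree

Set
$$\rho=A\sqrt L,\qquad r_l=2^l\rho\ \ (l\in\mathbb Z),\qquad h=\lceil\log_2(Ak)\rceil,\qquad R=r_h,$$
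$$J=\lceil20AL\rceil,\qquad K=e^{7(h+1)J},\qquad w_0=\frac{\delta}{20kK},\qquad t=\lceil5\cdot10^4\log_2(2k)\rceil .$$
Both $K$ and $1/w_0$ are quasi-polynomial. Since $R\ge A^2k\sqrt L$, we have $R\ge8\sqrt n$ and $R^2\ge4\max(J,t)$. All windows from now on use this $R$. An atom is *heavy* if its weight is at least $w_0$, and *light* otherwise.

The following lemma finds a direction from a subspace that contains a constant fraction of its tensor power.

**Lemma 5 (Tensor Rounding).** *Let $Q$ project onto a subspace of dimension at most $k$ of the symmetric tensors in $(\mathbb R^{n+1})^{\otimes t}$. Draw independent standard Gaussian vectors $g_1,\dots,g_{t-1}$. Let $\hat u$ be a top unit eigenvector of the positive semidefinite matrix $\Phi$ defined by*
$$y^T\Phi y=|Q(g_1\otimes\dots\otimes g_{t-1}\otimes y)|^2 .$$
*For each unit vector $u$ with $|Qu^{\otimes t}|^2\ge1/2$,*
$$\Pr\big(\sin\angle(u,\hat u)<1/100\big)\ge\kappa:=\tfrac1{16}(81e)^{-t}.$$

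The proof is in Section S1. Put $B=2/\kappa+1$. Then $k\le B\le k^{O(1)}$, with an exponent independent of $A$.

**Proposition 2 (Candidate Tree).** *Let $m$ be the least integer with $r_{-m}\le\delta/2$. In quasi-polynomial time one can build a tree with levels $h,h-1,\dots,-m$, whose non-root nodes are points of $\mathbb R^n$. Every internal node has between $1$ and $B$ children, and the children of a non-root node $c$ at level $l$ lie within $r_l$ of $c$. With probability at least $0.96$:*

1. *Every heavy atom is within $r_h/8$ of a child of the root.*
2. *If a heavy atom is within $r_l$ of a non-root internal node at level $l$, then it is within $r_l/8$ of one of that node's children.*

*Proof.* The children of the root are the anchors of Lemma 3 with $w=w_0$. Their covering radius is at most $C(k+\sqrt{AL\log(Ak)})$, with $C$ independent of $A$. This is at most $R/8$ for large $A$.

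The tree has $O(L)$ levels, so it will have at most $B^{O(L)}$ nodes. This bound is quasi-polynomial. It therefore suffices to treat one node $c$, of radius $r=r_l\in(\delta/2,R]$, with inverse quasi-polynomial failure probability.

*Finding a subspace.* Let $v(x)=(1,(x-c)/r)^{\otimes t}$. By (1),
$$\mathbb E\,\mathrm{Re}\big[W_c\,v(\tilde Y)v(\tilde Y)^T\big]=\sum_iw_i\omega_c(x_i)\,v(x_i)v(x_i)^T .$$
By (2), the second moment of the Frobenius norm of this random matrix is at most $(242R^2/r^2)^{2t}$. Its dimension is at most $(n+1)^t$. Both are quasi-polynomial, so (F2) lets us estimate its mean within $w_0/8$.

Let $Q$ be the top-$k$ eigenprojector of the estimate, taken within the symmetric tensors. For a heavy atom $x$ with $|x-c|\le r$, Lemmas 2 and 4 give
$$|v(x)-Qv(x)|^2\le\tfrac12\le\tfrac12|v(x)|^2 .$$
Thus the unit vector $u$ proportional to $(1,(x-c)/r)$ satisfies the hypothesis of Lemma 5.

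*Drawing candidates.* Write the output of Lemma 5 as $\hat u=(\hat u_0,\hat u')$. Form the candidate $c+r\hat u'/\hat u_0$, discarding it if $\hat u_0=0$. On the unit sphere, the map $u\mapsto u'/u_0$ has derivative of norm at most $u_0^{-2}$. Our vector $u$ makes an angle at most $\pi/4$ with the first axis. Hence, with probability at least $\kappa$, the candidate is within $r/40$ of $x$.

*Pruning.* Make $N$ independent draws. Call a candidate *popular* if at least $\kappa N/2$ candidates lie within $r/20$ of it. Select a maximal set of popular candidates at pairwise distances greater than $r/10$. Their balls of radius $r/20$ are disjoint, so at most $2/\kappa$ are selected.

By Chebyshev's inequality, except with probability $4/(\kappa N)$, at least $\kappa N/2$ candidates lie within $r/40$ of $x$. These are all popular. Some selected point is then within $r/40+r/10=r/8$ of $x$. A quasi-polynomial $N$ suffices for a union bound over all atoms and nodes.

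Finally, project the selected points onto the ball of radius $r$ around $c$. This does not increase their distances from $x$. These points, together with $c$, are the children. ∎

Let $S$ be the set of leaves. It has quasi-polynomial size. By induction on the levels, **every heavy atom is within $\delta/2$ of $S$.**

### 3.6 Estimation of the Kernel Values

We next estimate $G^\gamma_\mu(z)$. Equation (1) lets us estimate a polynomial approximation of the kernel. However, that polynomial is very large at distant atoms, so we must suppress their contribution. The tree provides a way to do so.

Given a sample, start at the root. For $l=h,\dots,1$, move from the current level-$l$ node to its child nearest to the view $Y_l$. Denote the resulting level-$0$ node by $\hat c$.

**Lemma 6 (Decoding).** *Fix a tree with properties 1 and 2. If the sample comes from a heavy atom $x$, then*
$$\Pr\big(|\hat c-x|>3r_l\big)\le e^{-2^l\rho^2/100}\qquad(0\le l\le h-1).$$

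*Proof.* Call step $j$ successful if the chosen child is within $r_j/2=r_{j-1}$ of $x$. Suppose all earlier steps were successful. Then some child $c^*$ is within $r_j/8$ of $x$.

Choosing a child $c'$ at distance $D>r_j/2$ from $x$ requires
$$2\langle Y_j-x,c'-c^*\rangle\ge D^2-|c^*-x|^2\ge\tfrac{15}{16}D^2 .$$
Since $|c'-c^*|\le5D/4$, a centered Gaussian of variance $2^{j+1}$ must then exceed $3D/8\ge3r_j/16$. The view $Y_j$ is independent of the earlier choices. Thus step $j$ fails with conditional probability at most $Be^{-2^j\rho^2/120}$.

If steps $h,\dots,l+1$ succeed, the level-$l$ node is within $r_l$ of $x$. The remaining moves have total length at most $2r_l$. The probability in the lemma is therefore at most
$$\sum_{j>l}Be^{-2^j\rho^2/120}\le2Be^{-2^l\rho^2/60}.$$
Since $\rho^2=A^2L$ and $\log B=O(L)$ independently of $A$, the claim follows for large $A$. ∎

**Proposition 3 (Kernel Estimation).** *Fix a tree with properties 1 and 2. In quasi-polynomial time one can compute numbers $\hat G^\gamma(z)$ such that, with probability at least $0.99$,*
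$$|\hat G^\gamma(z)-G^\gamma_\mu(z)|\le\delta\qquad\text{for all }z\in S,\ \gamma\in\{1/4,1/2\}.$$

The proof is in Section S2.

### 3.7 Fitting of the Weights

We find a probability measure $\nu$ on $S$ satisfying the linear constraints
$$|G^\gamma_\nu(z)-\hat G^\gamma(z)|\le3\delta\qquad\text{for all }z\in S,\ \gamma\in\{1/4,1/2\}. \tag{3}$$
We then apply Theorem 2 to $\nu$ and return the result. If no solution is found, we return an arbitrary point mass.

As shown below, on the success event (3) is feasible even with $2\delta$ in place of $3\delta$. We may thus round its coefficients to rationals with $O(L)$ bits and use a polynomial-time linear programming algorithm.

## 4 Theoretical Evaluations

### 4.1 Accuracy and Efficiency

*Proof of Theorem 1.* The events in Propositions 1–3 hold together with probability at least $0.92$. Assume that they hold, and let $\mu$ denote the projected measure.

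Move each heavy atom to a point of $S$ within distance $\delta/2$, and move each light atom to any point of $S$. Call the resulting probability measure $\mu'$. It has at most $k$ atoms.

The light atoms have total weight at most $\delta/2$. For $\gamma\le1/2$, the function $x\mapsto e^{-\gamma|x-z|^2}$ is $1$-Lipschitz with values in $[0,1]$. Consequently,
$$d_{\rm TV}(p_\mu,p_{\mu'})\le\delta,\qquad\sup_z|G^\gamma_\mu(z)-G^\gamma_{\mu'}(z)|\le\delta .$$
Thus $\mu'$ satisfies (3) with tolerance $2\delta$.

Any solution $\nu$ of (3) has $|G^\gamma_\nu-G^\gamma_{\mu'}|\le5\delta$ on $S$. Both measures are supported on $S$, so
$$\|\nu-\mu'\|_\gamma^2=\int(G^\gamma_\nu-G^\gamma_{\mu'})\,d(\nu-\mu')\le10\delta\qquad(\gamma=1/4,\,1/2).$$
Apply Theorem 2 with $\mu'$ and $\Delta=\sqrt{10\delta}$. It returns $\hat\mu$ with at most $k$ atoms and
$$d_{\rm TV}(p_{\mu'},p_{\hat\mu})\le9k^{3/4}\delta^{1/4}.$$
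Including the projection, the total error is at most $2\delta+9k^{3/4}\delta^{1/4}\le\varepsilon$.

Proposition 1 has polynomial cost. Each later sample is projected in $O(dk^2)$ operations. The tree and the kernel estimates have quasi-polynomial cost, and the linear program and the compression take time polynomial in $|S|$, $n$ and $L$. This proves the stated bound. ∎

### 4.2 Generalization to an Unknown Variance

**Theorem 3 (Unknown Common Variance).** *Suppose the components have covariance $\sigma^2I$ for an unknown $\sigma>0$. With $\mathrm{poly}(d)(k/\varepsilon)^{O(\log k)}$ samples and operations, one can find a mixture of at most $k$ spherical Gaussians with a common variance that is within total variation distance $\varepsilon$ of the target, with probability at least $4/5$.*

*Proof.* Let $D$ be the smallest pairwise distance among $k+1$ samples. Two of them share a component, so Markov's inequality gives $D\le15\sigma\sqrt d$ with probability at least $0.99$. Any given pair is within distance $s$ with probability at most $s/\sigma$. Hence $D\ge\sigma/(100k^2)$ with probability at least $0.99$.

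Let $N$ be the sample bound of Theorem 1. Cover $[D/(15\sqrt d),100k^2D]$ by a geometric grid of ratio $1+\varepsilon/(CN\sqrt d)$, for a large constant $C$. Some grid value $\hat\sigma$ satisfies
$$d_{\rm TV}\big(N(0,\sigma^2I),N(0,\hat\sigma^2I)\big)\le\frac{\varepsilon}{100N}.$$
Run Theorem 1 on rescaled data for every grid value. Its time bound holds for every input. The run for $\hat\sigma$ produces a $2\varepsilon$-accurate hypothesis with probability at least $0.89$.

We can sample from all the hypotheses and evaluate their densities. Given such a list containing a $2\varepsilon$-accurate member, the tournament of [17] selects an $O(\varepsilon)$-accurate member with probability at least $0.99$. Its cost is polynomial in the list size, $d$, $k$ and $1/\varepsilon$. Rescaling $\varepsilon$ completes the proof. ∎

### 4.3 Limitations

The running time is quasi-polynomial, so the polynomial-time question in [5] is not answered here. The sample size is also quasi-polynomial, whereas [3] uses polynomially many samples. We require a common covariance and uncontaminated data, and we do not analyze bit complexity. The constants are very large, and no practical performance is claimed.

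## 5 Conclusions and Future Directions

We have shown that arbitrary mixtures of $k$ spherical Gaussians with a common variance can be learned with at most $k$ components in time $\mathrm{poly}(d)(k/\varepsilon)^{O(\log k)}$. The exponential search over $k$-tuples of means is replaced by a linear program over candidates, followed by compression. The second kernel norm forces the candidate features to be nearly $k$-dimensional, and the first converts this into a total variation bound.

Two directions seem natural. One is to allow a separate variance for each component, where a wide Gaussian can itself be a mixture of narrow ones. The other is to apply the compression step to further latent variable models for which overfitted learners are known.

## Supplementary Material

### S1 Proof of Lemma 5

Put $U=uu^T$, $U^\perp=I-U$ and $\theta=10^{-4}$. Define
$$F=\theta\,u^T\Phi u-\operatorname{tr}(U^\perp\Phi).$$
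If $F>0$, then $\Phi\ne0$, and its top eigenvalue $\lambda$ satisfies
$$\lambda|U^\perp\hat u|^2\le\operatorname{tr}(U^\perp\Phi)<\theta\,u^T\Phi u\le\theta\lambda .$$
It therefore suffices to prove $\Pr(F>0)\ge\kappa$.

**A tilted law.** Let $\Pr_u$ be the law under which the $g_j$ are independent $N(u,I)$. Then $\mathbb E_ug_jg_j^T=2U+U^\perp$. For any symmetric matrix $H$,
$$\mathbb E_u\operatorname{tr}(H\Phi)=\operatorname{tr}\Big(Q\big[(2U+U^\perp)^{\otimes(t-1)}\otimes H\big]\Big).$$

For $I\subseteq\{1,\dots,t\}$, let $E_I$ be the tensor product with $U^\perp$ in the positions of $I$ and $U$ elsewhere. These projectors sum to the identity. The range of $Q$ consists of symmetric tensors, so $\operatorname{tr}(QE_I)$ depends only on $|I|$. Put $b_j=\sum_{|I|=j}\operatorname{tr}(QE_I)$. Then
$$b_j\ge0,\qquad\sum_jb_j\le k,\qquad b_0\ge\tfrac12 .$$
A fraction $j/t$ of the sets of size $j$ contain the last position. Hence
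$$X:=\mathbb E_u[u^T\Phi u]=\sum_j2^{t-1-j}\Big(1-\frac jt\Big)b_j>0,\qquad X':=\mathbb E_u\operatorname{tr}(U^\perp\Phi)=\sum_j2^{t-j}\frac jt\,b_j .$$

Let $\bar\jmath$ be the mean of the distribution proportional to $2^{-j}b_j$. By Jensen's inequality,
$$2^{\bar\jmath}\le\frac{\sum_jb_j}{\sum_j2^{-j}b_j}\le2k .$$
Thus $\bar\jmath/t\le\theta/5$, and
$$\frac{X'}X=\frac{2\bar\jmath/t}{1-\bar\jmath/t}\le\frac\theta2 .$$
It follows that $\mathbb E_uF\ge\theta X/2$.

**From expectation to probability.** The variable $u^T\Phi u$ is a sum of squares of polynomials of degree at most $t$. By (F3) and the triangle inequality, its $L^2(\Pr_u)$ norm is at most $3^tX$. Since $F\le\theta\,u^T\Phi u$, Cauchy–Schwarz gives
$$\theta X/2\le\mathbb E_u[F\,\mathbb 1_{F>0}]\le\theta\,3^tX\,\Pr\nolimits_u(F>0)^{1/2}.$$
So $\Pr_u(F>0)\ge9^{-t}/4$.

The likelihood ratio of $\Pr_u$ with respect to the original law has second moment $e^{t-1}$. A second application of Cauchy–Schwarz gives
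$$\Pr(F>0)\ge e^{-t}\,\Pr\nolimits_u(F>0)^2\ge\kappa.\qquad∎$$

### S2 Proof of Proposition 3

Fix $z\in S$ and $\gamma\in\{1/4,1/2\}$.

**The polynomial.** We use the classical fact that an exponential can be approximated on a long interval with degree proportional to the square root of its length (see [18]). The needed form follows from (F4).

Let $f$ be the degree-$J$ Chebyshev interpolant of $e^{-\gamma s}$ on $[0,64\rho^2]$. Substitute $s=32\rho^2(1+y)$ and take $\varrho=e^{1/A}$. Inside the corresponding ellipse,
$$|e^{-\gamma s}|\le\exp\big(16\rho^2(\cosh(1/A)-1)\big)\le e^{16L}.$$
Since $J\ge20AL$ and $e^{-L}\le\delta\le A^{-4}$, we obtain
$$|f(s)-e^{-\gamma s}|\le4Ae^{-4L}\le\delta/10\qquad(0\le s\le64\rho^2). \tag{4}$$
In particular $|f|\le2$ on this interval. The second part of (F4) gives
$$|f(s)|\le2\Big(3+\frac{|s|}{16\rho^2}\Big)^J\qquad(s\in\mathbb C). \tag{5}$$

**The estimator.** From one sample, form
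$$\Xi=W_z\cdot\mathbb 1\{|\hat c-z|\le4\rho\}\cdot\mathrm{Re}\,f\big((\tilde Y-z)^T(\tilde Y-z)\big).$$
The transpose involves no complex conjugation. Given the atom $x$, the three factors are independent. Write $D=|x-z|$ and $\chi(x)=\Pr(|\hat c-z|\le4\rho\mid x)$. By (1),
$$\mathbb E[\Xi\mid x]=\omega_z(x)\,\chi(x)\,f(D^2).$$
Note that $2(484\cdot4^h)^J\le K$. Combining (2) and (5), with $q=2J$ and $q=4J$, gives for every $x$
$$\omega_z(x)|f(D^2)|\le K,\qquad\mathbb E[\Xi^2\mid x]\le K^2. \tag{6}$$

We now bound the bias $\beta(x)=\big|\mathbb E[\Xi\mid x]-e^{-\gamma D^2}\big|$.

**Heavy atoms with $D\le8\rho$.** By (4),
$$\beta(x)\le\delta/10+\big(1-\omega_z(x)\chi(x)\big)e^{-\gamma D^2}.$$
If $D\le\rho$, Lemma 2 and Lemma 6 with $l=0$ give $1-\omega_z\chi\le2e^{-\rho^2/100}$. If $D>\rho$, then $e^{-\gamma D^2}\le e^{-\rho^2/4}$. Since $\rho^2=A^2L$, in both cases $\beta(x)\le\delta/5$.

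**Heavy atoms with $D>8\rho$.** Let $l$ be the largest integer in $[0,h-1]$ with $8r_l<D$. The event $|\hat c-z|\le4\rho$ implies $|\hat c-x|>3r_l$. By Lemma 6,
$$\chi(x)\le e^{-2^lA^2L/100}.$$

We also have $\omega_z(x)|f(D^2)|\le e^{7(l+2)J}$. For $l<h-1$, this follows from (5) and $D\le16r_l$. For $l=h-1$, it is (6).

Using $J\le21AL$ and $l+2\le2^{l+1}$, we get
$$|\mathbb E[\Xi\mid x]|\le\exp\big(2^lL(294A-A^2/100)\big)\le e^{-A^2L/200}$$
for large $A$. Also $e^{-\gamma D^2}\le e^{-16\rho^2}$. Again $\beta(x)\le\delta/5$.

**Light atoms.** By (6), $\beta(x)\le K+1$. Their total contribution to the bias is at most $kw_0(K+1)\le\delta/10$.

Altogether, $|\mathbb E\Xi-G^\gamma_\mu(z)|\le\delta/2$. Let $\hat G^\gamma(z)$ be the average of $\lceil800|S|K^2/\delta^2\rceil$ independent copies of $\Xi$. By (6) and (F2), its sampling error exceeds $\delta/2$ with probability at most $1/(200|S|)$. A union bound over the $2|S|$ estimates proves the accuracy claim. The number of samples and the cost per sample are quasi-polynomial. ∎

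## References

[1] K. Pearson, "Contributions to the mathematical theory of evolution," *Philosophical Transactions of the Royal Society of London A*, 1894.

[2] H. Ashtiani, S. Ben-David, N. Harvey, C. Liaw, A. Mehrabian, and Y. Plan, "Near-optimal sample complexity bounds for robust learning of Gaussian mixtures via compression schemes," *Journal of the ACM*, 2020.

[3] A. T. Suresh, A. Orlitsky, J. Acharya, and A. Jafarpour, "Near-optimal-sample estimators for spherical Gaussian mixtures," *NeurIPS*, 2014.

[4] I. Diakonikolas and D. M. Kane, "Small covers for near-zero sets of polynomials and learning latent variable models," *FOCS*, 2020. arXiv:2012.07774.

[5] T. N. Do and H. Q. Dao, "Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures," arXiv:2611.36890, 2026.

[6] A. Moitra and G. Valiant, "Settling the polynomial learnability of mixtures of Gaussians," *FOCS*, 2010.

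[7] A. Gretton, K. Borgwardt, M. Rasch, B. Schölkopf, and A. Smola, "A kernel two-sample test," *Journal of Machine Learning Research*, 2012.

[8] S. Janson, *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

[9] L. N. Trefethen, *Approximation Theory and Approximation Practice*. SIAM, 2013.

[10] N. Doss, Y. Wu, P. Yang, and H. H. Zhou, "Optimal estimation of high-dimensional Gaussian location mixtures," *Annals of Statistics*, 2023.

[11] H. He and G. Cheng, "Sharp proper estimation of fixed-component Gaussian location mixtures in polynomial time," arXiv:2608.12701, 2026.

[12] B. Barak, J. Kelner, and D. Steurer, "Dictionary learning and tensor decomposition via the sum-of-squares method," *STOC*, 2015.

[13] S. Hayakawa, H. Oberhauser, and T. Lyons, "Positively weighted kernel quadrature via subsampling," *NeurIPS*, 2022.

[14] I. Diakonikolas and D. M. Kane, "Implicit high-order moment tensor estimation and learning latent variable models," arXiv:2411.15669, 2024.

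[15] J. Leiner, B. Duan, L. Wasserman, and A. Ramdas, "Data fission: splitting a single data point," *Journal of the American Statistical Association*, 2023.

[16] S. Vempala and G. Wang, "A spectral algorithm for learning mixture models," *Journal of Computer and System Sciences*, 2004.

[17] C. Daskalakis and G. Kamath, "Faster and sample near-optimal algorithms for proper learning mixtures of Gaussians," *COLT*, 2014.

[18] S. Sachdeva and N. K. Vishnoi, "Faster algorithms via approximation theory," *Foundations and Trends in Theoretical Computer Science*, 2014.
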